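\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts,mathtools,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cle}{\mathcal{E}}
\newcommand{\clf}{\mathcal{F}}
\newcommand{\clg}{\mathcal{G}}
\newcommand{\clh}{\mathcal{H}}
\newcommand{\clj}{\mathcal{J}}
\newcommand{\cll}{\mathcal{L}}
\newcommand{\clu}{\mathcal{U}}
\newcommand{\clv}{\mathcal{V}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfq}{\mathsf{q}}
\newcommand{\sfu}{\mathsf{u}}
\newcommand{\sfw}{\mathsf{w}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Corollary}[Theorem]{\sc Corollary}
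\theoremstyle{definition}
\newtheorem{Example}[Theorem]{\sc Example}
\newtheorem{Remark}[Theorem]{\sc Remark}

\begin{document}

\title[Conductivity functions which are not limits of laminates]{Planar three-phase conductivity functions which are not limits of laminates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the effective conductivity of a periodic composite in the plane as a matrix function of the conductivities of its isotropic phases. By a theorem of Milton (\cite{Mil86}), for two phases every such function is a limit of conductivity functions of hierarchical laminates. We show that this is false for three phases. Thus laminates generate all planar conductivity functions if and only if there are at most two phases. We also show that the corresponding theorem of Clark and Milton for polycrystals (\cite{ClarkMil}) fails once a single isotropic phase is added. Both results follow from a rigidity theorem for decompositions of a matrix function by positive kernels, applied to a periodic network with forty-eight resistors in its period cell.
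\end{abstract}

\maketitle

\section{Introduction}

Let $\chi=(\chi_1,\ldots,\chi_n)$ be the indicator functions of a measurable partition of $\R^2$ which is periodic with a square period cell $Q$. We call $\chi$ an \emph{$n$-phase composite}. We write $\R_+=(0,\infty)$, and $A[\xi]=\xi^TA\xi$ for a symmetric matrix $A$. If the $a$-th phase is an isotropic conductor of conductivity $x_a$, then the effective conductivity is the positive definite $2\times 2$ matrix given by
\begin{equation}\label{cell}
\sigma_\chi(x)[\xi]=\min_u\frac{1}{|Q|}\int_Q\sum_{a=1}^n x_a\chi_a\,|\xi+\nabla u|^2\quad (x\in\R_+^n,\ \xi\in\R^2),
\end{equation}
where $u$ runs over the periodic functions in $H^1_{\rm loc}(\R^2)$. The map $x\mapsto\sigma_\chi(x)$ is the \emph{conductivity function} of $\chi$.

The simplest composites are the layered ones. For positive definite matrices $A'$ and $A''$, a unit vector $\nu\in\R^2$ and $0<\theta<1$, the \emph{laminate} of $A'$ and $A''$ with normal $\nu$ and proportions $\theta$, $1-\theta$ is the matrix $A$ defined by
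\begin{equation}\label{lam}
A[\xi]=\min_{r\in\R}\Big(\theta A'[\xi+(1-\theta)r\nu]+(1-\theta)A''[\xi-\theta r\nu]\Big).
\end{equation}
For a family $\clg$ of functions with positive definite values, we denote by $\cll(\clg)$ the smallest class of functions which contains $\clg$ and is closed under \eqref{lam}, with $\nu$ and $\theta$ independent of $x$. Its members are the conductivity functions of the \emph{hierarchical laminates} made of the materials in $\clg$. There is no bound on the number of laminations. We set
\[
\cll_n:=\cll(\{x_1I,\ldots,x_nI\}),
\]
and a bar over a class of functions denotes its closure under pointwise convergence.

Conductivity functions extend holomorphically to a product of half-planes, where they have positive real part. Since the work of Bergman (\cite{Berg}), Milton (\cite{Mil87}) and Golden and Papanicolaou (\cite{GP}), this has been used to turn bounds for composites into interpolation problems of Nevanlinna-Pick type. To know whether such bounds are optimal, one has to know which functions come from a geometry. Hierarchical laminates are the standard candidates, as their functions are explicit. For two phases in the plane nothing else is needed (\cite{Mil86}; see also \cite[Chapter 18]{MilBook}).

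\begin{Theorem}[Milton]\label{Milton}
For every planar two-phase composite $\chi$, we have $\sigma_\chi\in\overline{\cll_2}$.
\end{Theorem}

Clark and Milton (\cite{ClarkMil}) proved the same for planar polycrystals, where the two variables are the principal conductivities of the crystal. How far laminates can imitate arbitrary composites is a recurring theme of Milton's list of open problems (\cite{Mil21}). In the present setting it takes the following form.

\medskip
\textbf{Question:} \textit{Is the conductivity function of every planar composite with $n\ge 3$ isotropic phases a limit of conductivity functions of hierarchical laminates?}
\medskip

To our knowledge this has not been answered for $n=3$. The closest negative results which we know concern systems of equations. Building on \v{S}ver\'ak's example (\cite{Sverak}), Milton constructed a seven-phase elastic composite in three dimensions which no laminate imitates (\cite[Chapter 31]{MilBook}). Grabovsky (\cite{Grab}) found, for several coupled fields in the plane, a relation which is preserved by lamination but not by homogenization. Here there is one scalar equation and, by homogeneity, there are only two free parameters. Moreover, a competing laminate may use the three materials in a way which bears no resemblance to the given composite.

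We answer the question in the negative by means of a general rigidity theorem. Following \cite{Mil87}, by a \emph{subspace collection} we mean a finite-dimensional real Hilbert space with two orthogonal decompositions
\[
\clh=\clh_1\oplus\clh_2\oplus\clh_3=\clu\oplus\cle\oplus\clj,
\]
together with a linear isomorphism $\iota:\R^2\to\clu$. Let $P_a$ be the orthogonal projection onto $\clh_a$, and for $x=(x_1,x_2,x_3)$ put $X=\sum_ax_aP_a$. The \emph{effective function} of the collection is given by
\begin{equation}\label{eff}
A(x)[\xi]=\min_{w\in\cle}\langle X(\iota\xi+w),\iota\xi+w\rangle\quad(x\in\R_+^3).
\end{equation}
A \emph{resonance} at $x\in(\C\cup\{\infty\})^3$ is a non-zero pair $(w,k)$ in the complexification $\cle_\C\times\clj_\C$ such that
\[
P_ak=x_aP_aw\quad(a=1,2,3),
\]
where for $x_a=\infty$ the equation is read as $P_aw=0$. We say that $x$ is \emph{non-real} if two of its coordinates lie in $\C\setminus\{0\}$ and have a non-real ratio. Finally, $\cll^+$ denotes the class $\cll(\clg)$ generated by all the pencils
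\[
x_1S_1+x_2S_2+x_3S_3,
\]
where the $S_a$ are positive semi-definite $2\times2$ matrices with a positive definite sum. This class contains $\cll_3$.

\begin{Theorem}\label{Main1}
Let $A$ be the effective function of a subspace collection with $\dim\clh_1\ge3$. Suppose that
\begin{enumerate}
\item[\textup{(N)}] there is no resonance at any non-real point, and
\item[\textup{(R)}] every symmetric operator $C$ on $\clh$ which commutes with $P_1,P_2,P_3$ and satisfies $C\cle\perp\clj$ is a scalar.
\end{enumerate}
Then $A\notin\overline{\cll^+}$.
\end{Theorem}

The proof is given in Section~\ref{Sec3} (see Theorem~\ref{Main}). A dimension count indicates why three phases behave differently from two. Let $N=\dim\clh$, let $\cle$ and $\clj$ have equal dimension, and let the phases have equal dimension. Then (R) imposes $(N/2-1)^2$ linear equations. There are about $N^2/6$ unknowns for three phases, but more than $N^2/4$ for two.

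We verify (N) and (R) for a periodic planar resistor network, and then realize the network as a high contrast limit of composites. This answers the question for every $n$.

\begin{Theorem}\label{Three}
There exist a planar three-phase composite $\chi$ with polygonal phases, a finite set $F\subset\R_+^3$ and $\delta>0$ such that
\[
\max_{x\in F}\|\sigma_\chi(x)-\sigma(x)\|\ge\delta\quad(\sigma\in\cll_3).
\]
Consequently, the conductivity functions of all planar $n$-phase composites belong to $\overline{\cll_n}$ if and only if $n\le2$.
\end{Theorem}

The difference is visible at arbitrarily low contrast, and in finitely many terms of the weak contrast expansion (see Corollary~\ref{Weak}). The same network shows that the theorem of Clark and Milton does not survive the addition of one isotropic phase (see Theorem~\ref{Poly}).

We borrow several ideas. The kernel identity \eqref{dec} below comes from the theory of the Bessmertny\u{\i} class (\cite{Bess, KV}) and is a homogeneous form of the Agler decomposition. Uniqueness of Agler decompositions was studied by Knese (\cite{Knese}) and by Bickel and Knese (\cite{BK}), and our use of one-variable slices is close to Kummert's (\cite{Kum}). The last step in the proof of Theorem~\ref{Main1} is in the spirit of the connectedness theorems for rank-one convex hulls (\cite{Kirch, Mat}). The approximation of high contrast media by networks is classical (see \cite{BP}).

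Section~\ref{Sec2} collects the known facts which we need and attaches a tree of kernels to each laminate. In Section~\ref{Sec3} we prove the rigidity theorem and construct the network. Composites of three isotropic phases, and polycrystals with an isotropic phase, are treated in Section~\ref{Sec4}.

\section{Background materials}\label{Sec2}

For a function $K:\R_+^3\times\R_+^3\to M_2(\R)$ and a finite set $F\subset\R_+^3$, we denote by $K|_F$ the block matrix $[K(y,x)]_{y,x\in F}$. We call $K$ a \emph{kernel} if every $K|_F$ is symmetric and positive semi-definite. Equivalently, $K(y,x)=f(y)^Tf(x)$ for some operators $f(x)$ from $\R^2$ into a real Hilbert space. We use the following standard fact, known as the lurking isometry argument (see \cite{AglerM}).

\begin{Lemma}\label{Lurk}
Suppose that $f(y)^Tf(x)=h(y)^Th(x)$ for all $x,y$ in a set $\Omega$. Then there is an isometry $\Theta$, defined on the span of the ranges of the $h(x)$, such that $f(x)=\Theta h(x)$ for all $x\in\Omega$.
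\end{Lemma}

A \emph{decomposition} of a symmetric matrix function $A$ on $\R_+^3$ is a triple of kernels $K=(K_1,K_2,K_3)$ such that
\begin{equation}\label{dec}
A(x)=\sum_{a=1}^3x_aK_a(y,x)\quad(x,y\in\R_+^3).
\end{equation}
Interchanging $x$ and $y$, transposing and subtracting, we get
\begin{equation}\label{diff}
A(x)-A(y)=\sum_{a=1}^3(x_a-y_a)K_a(y,x).
\end{equation}

We need two facts from homogenization theory (see \cite{MT}, \cite[Chapters 1 and 2]{Allaire}). Let $\gamma$ be a periodic, bounded and uniformly positive definite field of symmetric matrices. Its effective tensor $\gamma^*$ is defined by \eqref{cell} with the integrand $\gamma[\xi+\nabla u]$. The first fact is the dual variational principle: for every periodic divergence free field $j\in L^2_{\rm loc}$ with mean $\eta$,
\begin{equation}\label{dual}
(\gamma^*)^{-1}[\eta]\le\frac1{|Q|}\int_Q\gamma^{-1}[j].
\end{equation}
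The second is reiterated homogenization. For a finite family $\clg=\{G_1,\ldots,G_n\}$, the conductivity function of a \emph{composite of the materials in $\clg$} is $x\mapsto(\sum_i\chi_iG_i(x))^*$.

\begin{Theorem}[Murat and Tartar]\label{Reit}
Divide $Q$ into finitely many squares and assign a member of $\cll(\clg)$ to each of them. Let $\sigma(x)$ be the effective tensor of the resulting piecewise constant field. Then $\sigma$ lies in the closure of the set of conductivity functions of composites of the materials in $\clg$ with polygonal phases.
\end{Theorem}

This is usually stated for one value of $x$, but the same geometries serve for any finite set of values. Indeed, fine layers $H$-converge to \eqref{lam} along a sequence of geometries which does not depend on $A'$ and $A''$. Moreover, $H$-convergence is local and metrizable, and $\gamma\mapsto\gamma^*$ is continuous for it. So the usual diagonal argument can be run for finitely many $x$ at once.

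We now record the only properties of laminates which enter our proof.

\begin{Proposition}\label{Tree}
Let $A\in\cll^+$. Then there is a finite rooted binary tree, with a triple of kernels $K^\omega$ at each node $\omega$, which has the following properties. Put $B^\omega(y,x)=\sum_ax_aK^\omega_a(y,x)$, and let $F\subset\R_+^3$ be any non-empty finite set.
\begin{enumerate}[\upshape(i)]
\item The triple at the root is a decomposition of $A$. If $\omega$ has children $\omega'$ and $\omega''$, then $K^\omega=K^{\omega'}+K^{\omega''}$.
\item The matrix $B^\omega|_F$ has rank $2$. If $\omega$ is a leaf, then each $K_a^\omega|_F$ has rank at most $2$.
\item Let $\omega'$ be a child of $\omega$. If $\mathbf p^TB^\omega|_F=0$ and $B^\omega|_F\,\mathbf q=0$, then $\mathbf p^TB^{\omega'}|_F\,\mathbf q=0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Consider one lamination \eqref{lam}, and let $\tau$ be a unit vector orthogonal to $\nu$. The minimizing $r$ is linear in $\xi$. So the two minimizing fields are $e'\xi$ and $e''\xi$, for matrices $e',e''$ with
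\begin{equation}\label{Ejump}
\theta e'+(1-\theta)e''=I,\qquad\tau^Te'=\tau^Te''=\tau^T.
\end{equation}
Stationarity in $r$ says that $\nu^TA'e'=\nu^TA''e''$. Inserting this in $A=\theta e'^TA'e'+(1-\theta)e''^TA''e''$, we obtain
\begin{equation}\label{Jjump}
\theta A'e'+(1-\theta)A''e''=A,\qquad\nu^TA'e'=\nu^TA''e''=\nu^TA.
\end{equation}
If $e'\xi=0$, then $\tau^T\xi=0$ and $\nu^TA\xi=0$, which forces $\xi=0$. Hence $e'$ is invertible, and so is $e''$.

Now take a tree of laminations which produces $A$, and let $A_\omega$ be the function at the node $\omega$. At the root set $E_\omega=I$ and $\theta_\omega=1$. For the children of $\omega$ set
\[
E_{\omega'}(x)=e'(x)E_\omega(x),\quad E_{\omega''}(x)=e''(x)E_\omega(x),\quad\theta_{\omega'}=\theta\theta_\omega,\quad\theta_{\omega''}=(1-\theta)\theta_\omega.
\]
Let $J_\omega=A_\omega E_\omega$ and $\widetilde B^\omega(y,x)=\theta_\omega E_\omega(y)^TJ_\omega(x)$. Since $I=\tau\tau^T+\nu\nu^T$, the second identities in \eqref{Ejump} and \eqref{Jjump} give
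\begin{equation}\label{child}
\widetilde B^{\omega'}(y,x)=\theta_{\omega'}\Big(E_\omega(y)^T\tau\tau^TJ_{\omega'}(x)+E_{\omega'}(y)^T\nu\nu^TJ_\omega(x)\Big),
\end{equation}
and similarly for $\omega''$. The first identities then give $\widetilde B^{\omega'}+\widetilde B^{\omega''}=\widetilde B^\omega$.

At a leaf we have $A_\omega(x)=\sum_ax_aS_a$, and we define $K^\omega_a(y,x)=\theta_\omega E_\omega(y)^TS_aE_\omega(x)$. At any other node we define $K^\omega$ as the sum over the leaves below it. Then $B^\omega=\widetilde B^\omega$ at the leaves, and hence at every node. At the root this is \eqref{dec}, which proves (i). As the matrices $E_\omega(x)$ and $J_\omega(x)$ are invertible, (ii) follows. For the same reason, the hypotheses of (iii) say that $\sum_yE_\omega(y)\mathbf p(y)=0$ and $\sum_xJ_\omega(x)\mathbf q(x)=0$. So (iii) follows from \eqref{child}.
\end{proof}

\section{Rigidity: Subspace collections and networks}\label{Sec3}

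We fix a subspace collection with effective function $A$. Transposes and the inner product are extended complex bilinearly. Let $\Gamma$ be the orthogonal projection onto $\cle$, and set
\[
D(x)=\det(\Gamma X|_\cle),\qquad h(x)=\iota-(\Gamma X|_\cle)^{-1}\Gamma X\iota.
\]
If $x_1,x_2,x_3$ lie in an open half-plane whose boundary passes through $0$, then a scalar multiple of $X$ has positive definite real part, and so $D(x)\ne0$. The function $h$ is homogeneous of degree $0$, and $Dh$ is a polynomial of degree at most $\dim\cle$. The range of $h(x)$ is a complement of $\cle$ in $\clu\oplus\cle$, and the range of $Xh(x)$ lies in $\clu\oplus\clj$. For $x\in\R_+^3$, the vector $h(x)\xi$ is the minimizer in \eqref{eff}. Since $h(y)-h(x)$ has its range in $\cle$, we have $A(x)=h(y)^TXh(x)$. Thus
\begin{equation}\label{canon}
K_a(y,x)=h(y)^TP_ah(x)\quad(a=1,2,3)
\end{equation}
is a decomposition of $A$. We first show that under (N) it is the only one.

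\begin{Lemma}\label{Span}
Assume \textup{(N)}.
\begin{enumerate}[\upshape(a)]
\item For each $a$, we have $\clj\cap\clh_a=\{0\}$. Equivalently, $P_a(\clu\oplus\cle)=\clh_a$.
\item For each $t\in\C\setminus\R$, the ranges of $P_1h(s,t,1)$, $s>0$, span $(\clh_1)_\C$. The same holds after any permutation of the indices.
\item As $x$ runs over $\R_+^3$, the ranges of $h(x)$ span $\clu\oplus\cle$, and the ranges of $Xh(x)$ span $\clu\oplus\clj$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) If $0\ne k\in\clj\cap\clh_1$, then $(0,k)$ is a resonance at $(\infty,i,1)$. The other indices are handled in the same way.

For the other two parts we use the following observation. Let $D(x)\ne0$, and let $g\in\clh_\C$ satisfy $g^Th(x)=0$. Put $w=(\Gamma X|_\cle)^{-1}\Gamma g$ and $k=Xw-g$. Then $\Gamma k=0$, and $k^Th(x)=w^TXh(x)=0$. Therefore
\begin{equation}\label{split}
g=Xw-k\quad\text{with }w\in\cle_\C,\ k\in\clj_\C.
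\end{equation}

(b) Let $g\in(\clh_1)_\C$ satisfy $g^Th(s,t,1)=0$ for all $s>0$. Then \eqref{split} holds with $w$ and $k$ rational in $s$. If the pair $(w,k)$ had a pole at $s_0\in\C$, its leading Laurent coefficient would be a resonance at $(s_0,t,1)$. So $w=\sum_lw_ls^l$ and $k=\sum_lk_ls^l$ are polynomials. Suppose that $w\ne0$, and let $l$ be its degree. The coefficient of $s^{l+1}$ in \eqref{split} gives $P_1w_l=k_{l+1}$, and so $P_1w_l=0$ by (a). The coefficient of $s^l$ gives $P_2k_l=tP_2w_l$ and $P_3k_l=P_3w_l$. Thus $(w_l,k_l)$ is a resonance at $(\infty,t,1)$, contrary to (N). Hence $w=0$, and $g=-k$ vanishes by (a).

(c) Let $g\in\clh$ satisfy $g^Th(x)=0$ on $\R_+^3$. Then \eqref{split} holds with $w$ rational and homogeneous of degree $-1$. Let $\Sigma$ be the set of $x\in\C^3$ at which $(w,k)\mapsto Xw-k$ is not injective on $\cle_\C\times\clj_\C$. This is an algebraic cone. By (N), each of its points is a complex multiple of a real vector. As the real projective plane contains no complex curve, $\Sigma$ has dimension at most one. Near a point outside $\Sigma$, the above map has a holomorphic left inverse, and so $w$ is holomorphic there. By the Hartogs theorem $w$ is entire. Being homogeneous of degree $-1$, it is zero. Thus $g\in\clj$, which proves the first assertion.

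If $g^TXh(x)=0$ on $\R_+^3$, we apply \eqref{split} to $Xg$ and get $g=w-X^{-1}k$. In the variables $z_a=1/x_a$, the function $k$ is rational and homogeneous of degree $-1$. By (N), the map $(w,k)\mapsto w-\sum_az_aP_ak$ is injective unless $z$ is a complex multiple of a real vector. As before $k=0$, and so $g\in\cle$.
\end{proof}

\begin{Proposition}\label{Unique}
Assume \textup{(N)}. Then \eqref{canon} is the only decomposition of $A$.
\end{Proposition}

\begin{proof}
Let $K'$ be a decomposition. Write $K'_a(y,x)=f_a(y)^Tf_a(x)$, and let $f$ be the column with entries $f_1,f_2,f_3$. By \eqref{dec},
\begin{align*}
\sum_ax_a\|f_a(y)\xi-f_a(x)\xi\|^2&=\sum_ax_aK_a'(y,y)[\xi]-A(x)[\xi]\\
&\le\Big(\max_a\frac{x_a}{y_a}\Big)A(y)[\xi]-A(x)[\xi].
\end{align*}
As $A$ is continuous and homogeneous of degree $1$, the function $f$ is continuous and homogeneous of degree $0$.

\textbf{Claim:} The function $Df$ is a polynomial.

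\textit{Proof of the claim.} Let $\ell$ be the intersection of $\R_+^3$ with a line of direction $d\in\R_+^3$. By \eqref{diff} and continuity,
\[
\sum_ad_aK_a'(y,x)=\sum_ad_aK_a(y,x)\quad(x,y\in\ell).
\]
By Lemma~\ref{Lurk}, on $\ell$ the function $f$ is obtained from $h$ by applying a fixed linear map. So $Df$ is a polynomial of degree at most $\dim\cle$ on $\ell$. We use this for three linearly independent directions $d$. Lagrange interpolation then shows that $Df$ is a polynomial on every small parallelepiped with these edge directions. Since $\R_+^3$ is connected, the claim follows.

In particular, we may assume that $f$ maps into a finite-dimensional space. Put $h_1=P_1h$. For fixed $t>0$, the identity \eqref{diff} and continuity give
\begin{equation}\label{slice}
f_1(s',t,1)^Tf_1(s,t,1)=h_1(s',t,1)^Th_1(s,t,1)\quad(s,s'>0).
\end{equation}
Let $t_0\in\C\setminus\R$. By Lemma~\ref{Span}(b), there are $s_i>0$ and $\xi_i\in\R^2$ such that the square matrix $M(t)$ with columns $h_1(s_i,t,1)\xi_i$ is invertible at $t_0$. Let $M'(t)$ have columns $f_1(s_i,t,1)\xi_i$. Then $\Theta=M'M^{-1}$ is a real rational matrix function. It is holomorphic at $t_0$, by the claim and because $D(s_i,t_0,1)\ne0$. For all but finitely many $t>0$, the matrix $\Theta(t)$ is the isometry which Lemma~\ref{Lurk} associates with \eqref{slice}. Therefore
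\begin{equation}\label{Theta}
\Theta(t)^T\Theta(t)=I\quad\text{and}\quad f_1(s,t,1)=\Theta(t)h_1(s,t,1)
\end{equation}
hold as identities of rational functions. The second identity determines $\Theta$, so $\Theta$ does not depend on $t_0$. Hence $\Theta$ has no non-real pole. By the first identity it is bounded on $\R$, and so it has no pole in $\R\cup\{\infty\}$ either. Thus $\Theta$ is constant. Now \eqref{Theta} and homogeneity give $K_1'=K_1$. The same proof applies to $K'_2$ and $K'_3$.
\end{proof}

We are ready to prove Theorem~\ref{Main1}, which we restate.

\begin{Theorem}\label{Main}
Let $A$ be the effective function of a subspace collection with $\dim\clh_1\ge3$ which satisfies \textup{(N)} and \textup{(R)}. Then $A\notin\overline{\cll^+}$.
\end{Theorem}

\begin{proof}
By Lemma~\ref{Span}(c), there is a finite set $F\subset\R_+^3$ such that the row operators
\[
\mathbf h=[h(x)]_{x\in F}:\R^{2|F|}\to\clu\oplus\cle,\qquad\mathbf k=[Xh(x)]_{x\in F}:\R^{2|F|}\to\clu\oplus\clj
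\]
are onto. By Lemma~\ref{Span}(a), $P_a\mathbf h$ maps onto $\clh_a$. Let $\Pi_a$ be the orthogonal projection onto $\ker P_a\mathbf h$. For a non-zero triple $L=(L_1,L_2,L_3)$ of positive semi-definite matrices of order $2|F|$, we define
\[
B(L)=\sum_aL_a\diag(x_aI_2)_{x\in F},\qquad\Lambda(L)=\sum_a\tr(\Pi_aL_a),\qquad\widehat L=\frac{L}{\sum_a\tr L_a}.
\]
We apply this notation to triples of kernels by restricting them to $F$.

The functional $\Lambda$ is linear and non-negative. Let $\clf$ be the set of triples with $L=\widehat L$ and $\Lambda(L)=0$. If $L\in\clf$, then $L_a$ vanishes on $\ker P_a\mathbf h$. So there is a unique symmetric operator $C_L$ commuting with $P_1,P_2,P_3$ such that $L_a=\mathbf h^TP_aC_L\mathbf h$ for each $a$. It depends continuously on $L$, and
\begin{equation}\label{BL}
B(L)=\mathbf h^TC_L\mathbf k.
\end{equation}
For the decomposition $K$ in \eqref{canon}, we have $\widehat K\in\clf$. Moreover, $C_L$ is a scalar if and only if $L=\widehat K$.

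\textbf{Claim:} The triple $\widehat K$ is an isolated point of $\{L\in\clf:\rank B(L)\le2\}$.

\textit{Proof of the claim.} Suppose not. Rescaling the operators $C_L$, we obtain symmetric operators $C_m\ne I$ commuting with the $P_a$ such that $C_m\to I$, $\tr C_m=\tr I$, and the bilinear form of $C_m$ on $(\clu\oplus\cle)\times(\clu\oplus\clj)$ has rank at most $2$. Put $\delta_m=\|C_m-I\|$. The $\clu\times\clu$ block of this form is $I_2+O(\delta_m)$, and the $\clu\times\clj$ and $\cle\times\clu$ blocks are $O(\delta_m)$. The Schur complement of the first block vanishes, so the $\cle\times\clj$ block is $O(\delta_m^2)$. Any limit point $C$ of $(C_m-I)/\delta_m$ therefore satisfies $C\cle\perp\clj$, $\|C\|=1$ and $\tr C=0$. This contradicts (R) and proves the claim.

Note that $\rank\widehat K_1=\dim\clh_1\ge3$. So we can choose a closed ball $\mathcal B$ of positive radius about $\widehat K$ with two properties:
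\begin{enumerate}[\upshape(1)]
\item $\widehat K$ is the only $L\in\mathcal B\cap\clf$ with $\rank B(L)\le2$;
\item $\rank L_1\ge3$ for every $L\in\mathcal B$.
\end{enumerate}

Suppose now that a net in $\cll^+$ converges pointwise to $A$, and consider the decompositions at the roots of the trees in Proposition~\ref{Tree}. By \eqref{dec} with $y=x$ and the Cauchy-Schwarz inequality, each value of these kernels is eventually bounded. So they converge pointwise along a universal subnet. The limit is a decomposition of $A$, and by Proposition~\ref{Unique} it is $K$. Hence there is a sequence of trees whose root triples $K^{(m)}$ satisfy $\widehat{K^{(m)}}\to\widehat K$. In particular,
\[
\eps_m:=\Lambda\big(\widehat{K^{(m)}}\big)\to0.
\]

By Proposition~\ref{Tree}(i) and (ii), every triple $K^\omega$ is non-zero on $F$, and $\widehat{K^\omega}$ is a convex combination of $\widehat{K^{\omega'}}$ and $\widehat{K^{\omega''}}$. In the $m$-th tree we start at the root, and always move to a child at which $\Lambda(\widehat{K^\omega})$ is smallest. Then $\Lambda(\widehat{K^\omega})\le\eps_m$ along the whole path. For large $m$ the path starts in $\mathcal B$. It ends outside $\mathcal B$, by (2) and Proposition~\ref{Tree}(ii). Let $L'_m$ be the first normalized triple on the path which lies outside $\mathcal B$, and let $L_m\in\mathcal B$ be that of its parent.

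Along a subsequence, $L_m\to L$ and $L_m'\to L'$. Both limits belong to $\clf$, and $L'\ne\widehat K$. Since $\rank B(L_m)=2$, property (1) gives $L=\widehat K$. By \eqref{BL}, $B(\widehat K)$ is a positive multiple of $\mathbf h^T\mathbf k$. It has rank $2$, and its left and right null spaces are $\mathbf h^{-1}(\cle)$ and $\mathbf k^{-1}(\clj)$. As the rank does not drop in the limit, the null spaces of $B(L_m)$ converge to these. So Proposition~\ref{Tree}(iii) passes to the limit and yields
\[
\langle\mathbf h\mathbf p,C_{L'}\mathbf k\mathbf q\rangle=\mathbf p^TB(L')\mathbf q=0\quad\big(\mathbf p\in\mathbf h^{-1}(\cle),\ \mathbf q\in\mathbf k^{-1}(\clj)\big).
\]
Since $\mathbf h$ and $\mathbf k$ are onto, $C_{L'}\cle\perp\clj$. By (R), $C_{L'}$ is a scalar, that is, $L'=\widehat K$. This contradiction completes the proof.
\end{proof}

It remains to find a collection which satisfies (N) and (R) and which can be drawn in the plane.

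\begin{Example}\label{Network}
Consider the square lattice $\Z^2$ with period $2\Z^2$. There are eight edges modulo the period. We write a function on the edges as a pair $(H,V)\in\R^8$, where $H_{ij}$ is its value on the edge from $(i,j)$ to $(i+1,j)$, and $V_{ij}$ is its value on the edge from $(i,j)$ to $(i,j+1)$. With $\alpha=(-1)^i$ and $\beta=(-1)^j$, the space $\R^8$ is the orthogonal sum of
\begin{align*}
\clu_0&=\operatorname{span}\{(1,0),(0,1)\},\\
\cle_0&=\operatorname{span}\{(\alpha,0),(0,\beta),(\alpha\beta,\alpha\beta)\},\\
\clj_0&=\operatorname{span}\{(\beta,0),(0,\alpha),(\alpha\beta,-\alpha\beta)\}.
\end{align*}
Here $\cle_0$ consists of the differences $(u_{i+1,j}-u_{ij},\,u_{i,j+1}-u_{ij})$ of periodic functions $u$ on the vertices. Likewise, $\clj_0$ consists of the differences $(\psi_{ij}-\psi_{i,j-1},\,\psi_{i-1,j}-\psi_{ij})$ of periodic functions $\psi$ on the faces, a face being labelled by its lower left corner. For $\xi\in\R^2$, let $\hat\xi\in\clu_0$ be the constant pair $(\xi_1,\xi_2)$.

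We replace each edge $e$ by three parallel branches $(e,a)$, where $a$ is read modulo $3$. The branch $(e,a)$ consists of a resistor of phase $a$ in series with a resistor of phase $a+1$. To be precise, fix eight distinct numbers $\lambda_e>1$ and twenty-four weights $c_{ea}>0$. Let $\clh$ be the $48$-dimensional space with an orthogonal basis $\{\sfp_{ea},\sfq_{ea}\}$, where
\[
\sfp_{ea}\in\clh_a,\qquad\sfq_{ea}\in\clh_{a+1},\qquad\|\sfp_{ea}\|^2=\|\sfq_{ea}\|^2=1/c_{ea}.
\]
Thus each $\clh_a$ has dimension $16$. Put
\[
\sfu_{ea}=\sfp_{ea}+\lambda_e\sfq_{ea},\qquad\sfw_{ea}=\lambda_e\sfp_{ea}-\sfq_{ea}.
\]
Let $\clv$ be the space of those $w\in\clh$ for which the \emph{voltage} $v_e=\langle w,\sfu_{ea}\rangle$ is independent of $a$ and $v=(v_e)$ lies in $\clu_0\oplus\cle_0$. Let $\cle\subset\clv$ be given by $v\in\cle_0$, and let
\[
\clj=\Big\{\sum_{e,a}j_{ea}\sfu_{ea}\ :\ \text{the \emph{current} }J_e=\sum_aj_{ea}\text{ satisfies }J\in\clj_0\Big\}.
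\]
Then $\clj\perp\clv$, $\dim\clv=29$ and $\dim\clj=19$, so that $\clj=\clv^\perp$. Let $\clu=\clv\ominus\cle$, and let $\iota\xi$ be the element of $\clu$ whose voltage lies in $\hat\xi+\cle_0$. This defines a subspace collection.

Put $r_{ea}(x)=1/x_a+\lambda_e^2/x_{a+1}$. On one branch, the least value of $\langle Xw,w\rangle$ for a given voltage $v_e$ is $v_e^2/\langle X^{-1}\sfu_{ea},\sfu_{ea}\rangle=c_{ea}v_e^2/r_{ea}(x)$. So the effective function is
\begin{equation}\label{netA}
A(x)[\xi]=\min_{v\in\hat\xi+\cle_0}\sum_em_e(x)v_e^2,\qquad m_e(x)=\sum_{a=1}^3\frac{c_{ea}}{r_{ea}(x)}.
\end{equation}
\end{Example}

\begin{Proposition}\label{Verify}
The collection in Example~\ref{Network} satisfies \textup{(R)} for all weights $c\in\R_+^{24}$, and it satisfies \textup{(N)} for all $c$ outside a proper algebraic subset. For such $c$, the function \eqref{netA} does not belong to $\overline{\cll^+}$.
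\end{Proposition}

\begin{proof}
We begin with (R). Let $C$ be as in that condition, and write $C(w,k)=\langle Cw,k\rangle$. This symmetric form vanishes on pairs of vectors of different phases. Fix edges $e$ and $e'$, possibly equal, and put $\lambda=\lambda_e$, $\mu=\lambda_{e'}$. Every $\sfw_{ea}$ lies in $\cle$, and every difference $\sfu_{ea}-\sfu_{eb}$ lies in $\clj$. Therefore
\[
\varphi_a:=C(\sfw_{ea},\sfu_{e'b})\ \text{is independent of }b,\qquad\varphi'_b:=C(\sfu_{ea},\sfw_{e'b})\ \text{is independent of }a.
\]
For $b=a+1$, the only entry of $C$ which can link the branches $(e,a)$ and $(e',b)$ is $\gamma=C(\sfq_{ea},\sfp_{e'b})$. For $b=a-1$, it is $\gamma'=C(\sfp_{ea},\sfq_{e'b})$. These two cases give
\begin{equation}\label{cycle}
\varphi_a=-\gamma,\quad\varphi'_{a+1}=\lambda\mu\gamma\qquad\text{and}\qquad\varphi_a=\lambda\mu\gamma',\quad\varphi'_{a-1}=-\gamma'.
\end{equation}
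Hence $\varphi'_{a+1}=(\lambda\mu)^2\varphi'_{a-1}$ for each $a$. Using this three times, we get $\varphi'_a=(\lambda\mu)^6\varphi'_a$. As $\lambda\mu>1$, all the quantities in \eqref{cycle} vanish.

For $b=a$ there are two entries, $\gamma_1=C(\sfp_{ea},\sfp_{e'a})$ and $\gamma_2=C(\sfq_{ea},\sfq_{e'a})$. They satisfy
\[
\lambda\gamma_1-\mu\gamma_2=\varphi_a=0,\qquad\mu\gamma_1-\lambda\gamma_2=\varphi'_a=0.
\]
So $\gamma_1=\gamma_2=0$ if $e\ne e'$, and $\gamma_1=\gamma_2$ if $e=e'$. Thus $C$ acts on the span of $\sfp_{ea}$ and $\sfq_{ea}$ as a scalar $\rho_{ea}$. The condition $C\cle\perp\clj$ now reads
\[
\sum_{e,a}\rho_{ea}v_ej_{ea}=0\quad\text{whenever }v\in\cle_0\text{ and }J\in\clj_0.
\]
Taking $v=(\alpha\beta,\alpha\beta)$ and $j$ supported on one edge with $J=0$, we see that $\rho_{ea}=\rho_e$ is independent of $a$. Then $\rho\in\R^8$ is orthogonal to all the pointwise products of an element of $\cle_0$ with an element of $\clj_0$. Among these products are
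\[
(\alpha,0),\ (\beta,0),\ (\alpha\beta,0),\ (0,\alpha),\ (0,\beta),\ (0,\alpha\beta),\ (1,-1).
\]
So $\rho$ is constant, and (R) holds.

We turn to (N). For a set $T$ of edges, let $d(T)$ and $d'(T)$ be the dimensions of the spaces of those elements of $\cle_0$ and of $\clj_0$, respectively, which are supported in $T$.

\textbf{Claim:} If $T$ is the support of a non-zero $v\in(\cle_0)_\C$, then $d(T)+d'(T)\le|T|-2$.

\textit{Proof of the claim.} The two spaces are orthogonal to each other and to the restrictions of $(1,0)$ and $(0,1)$ to $T$. This proves the claim when $T$ contains edges of both directions. Otherwise $v$ is a multiple of $(\alpha,0)$ or of $(0,\beta)$. Then $|T|=4$ and $d(T)=d'(T)=1$, and the claim holds again.

By cyclic symmetry and homogeneity, it suffices to treat resonances at the points $x=(s,t,1)$ with $s\in\C\cup\{\infty\}$ and $t\in\C\setminus\R$. At such a point $r_{e2}=1/t+\lambda_e^2$ is finite and non-zero. The functions $r_{e1}$ and $r_{e3}$ vanish at $s=-t/\lambda_e^2$ and $s=-\lambda_e^2$, respectively. These sixteen values of $s$ are distinct, so at most one $r_{ea}(x)$ vanishes. Let $(w,k)$ be a resonance at $x$. Let $v$ be the voltage of $w$, and write $k=\sum j_{ea}\sfu_{ea}$. Then
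\begin{equation}\label{Ohm}
c_{ea}v_e=r_{ea}(x)j_{ea},
\end{equation}
which is read as $j_{ea}=0$ when $r_{ea}(x)=\infty$.

Suppose that $v=0$. By \eqref{Ohm}, at most one $j_{ea}$ is non-zero. Since $J\perp\clu_0$, this one vanishes too, and so $k=0$. Hence $P_2w=P_3w=0$. Each branch contains at most one resistor of phase $1$ and has voltage zero, so $w=0$. This is excluded. Thus $v\ne0$, and we let $T$ be its support. We now count dimensions, allowing $c\in\C^{24}$.

If no $r_{ea}(x)$ vanishes, then $J_e=m_e(x)v_e$ for all $e$. Fix $x$ and $v$. The linear map $c\mapsto(m_e(x)v_e)_{e\in T}$ is onto $\C^T$, because $1/r_{e2}(x)\ne0$. So the condition $J\in(\clj_0)_\C$ confines $c$ to a subspace of codimension $|T|-d'(T)$. The point $x$ depends on two parameters, and the line $\C v$ on $d(T)-1$ parameters.

If $r_{e_0a}(x)=0$ for some $e_0$ and $a$, then $e_0\notin T$, and $J_e=m_e(x)v_e$ for $e\ne e_0$. So $J$ is supported in $T\cup\{e_0\}$. In the same way, $c$ is confined to a subspace of codimension at least $|T|-d'(T)-1$. Now $x$ depends on one parameter only.

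In either case, the weights $c$ in question lie in the projection of a constructible set of dimension at most
\[
24-|T|+d'(T)+d(T)+1\le23.
\]
There are finitely many cases, so all these weights lie in a proper algebraic subset of $\C^{24}$. This proves the assertion about (N). Such a subset cannot contain $\R_+^{24}$, and the last assertion follows from Theorem~\ref{Main}.
\end{proof}

\section{Two Applications}\label{Sec4}

A network has perfectly conducting vertices and insulating faces, while we have only three materials. We let the first and the third material play these roles as well. For $0<\eps<1$, put
\[
x^\eps=(x_1/\eps,\ x_2,\ \eps x_3).
\]

\begin{Proposition}\label{Realize}
Let $\clg$ be a finite family of diagonal pencils in $\cll^+$ such that
\begin{enumerate}[\upshape(a)]
\item $x_1I\in\clg$;
\item for $i=1,2$, each of $x_1,x_2,x_3$ is the $(i,i)$ entry of a member of $\clg$;
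\item there are $Z_\eps\in\cll(\clg)$ such that $Z_\eps(x^\eps)\to0$ as $\eps\to0$, for every $x\in\R_+^3$.
\end{enumerate}
Then there is a composite of the materials in $\clg$, with polygonal phases, whose conductivity function does not belong to $\overline{\cll^+}$.
\end{Proposition}

\begin{proof}
Fix weights as in Proposition~\ref{Verify}, so that the function $A$ in \eqref{netA} is not in $\overline{\cll^+}$.

We first build the edges. A laminate of diagonal matrices whose normal is a coordinate vector is diagonal. Its $(1,1)$ entry is the weighted harmonic mean or the weighted arithmetic mean of the $(1,1)$ entries, according to the normal. By (b), the entries $x_1/\eps$, $x_2$ and $\eps x_3$ are available at the point $x^\eps$. Let $\kappa>0$, and let $\eps\to0$.
\begin{itemize}
\item The arithmetic mean of $x_1/\eps$, with weight $\kappa\eps$, and $\eps x_3$ tends to $\kappa x_1$.
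\item The harmonic mean of $\eps x_3$, with weight $\eps/\kappa$, and $x_1/\eps$ tends to $\kappa x_3$.
\item If $\kappa<1$, the arithmetic mean of $x_2$, with weight $\kappa$, and $\eps x_3$ tends to $\kappa x_2$. If $\kappa>1$, the harmonic mean of $x_2$, with weight $1/\kappa$, and $x_1/\eps$ does so.
\end{itemize}
Now $m_e$ is the arithmetic mean, over $a$, of the harmonic means of $\frac32c_{ea}x_a$ and $\frac32c_{ea}\lambda_e^{-2}x_{a+1}$. The same considerations apply to $(2,2)$ entries. So for each edge $e$ there are diagonal functions $G_{e,\eps}\in\cll(\clg)$ such that the entry of $G_{e,\eps}(x^\eps)$ in the direction of $e$ tends to $m_e(x)$, for every $x$.

Next we tile the plane by unit squares, labelled by their lower left corners, with period $4\Z^2$. The square $(2i,2j)$ represents the vertex $(i,j)$ and is filled with $x_1I$. The square $(2i+1,2j+1)$ represents the face $(i,j)$ and is filled with $Z_\eps$. Each remaining square lies between two vertex squares, represents the edge $e$ joining them, and is filled with $G_{e,\eps}$. Let $\sigma_\eps(x)$ be the effective tensor of this field.

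\textbf{Claim:} For every $x\in\R_+^3$, we have $\sigma_\eps(x^\eps)\to\frac14A(x)$ as $\eps\to0$.

\textit{Proof of the claim.} Fix $x$ and $\xi$. Let $v$ be the minimizer in \eqref{netA}, and put $J_e=m_e(x)v_e$ and $\eta=A(x)\xi$. Then
\[
J\in\tfrac14\hat\eta+\clj_0\quad\text{and}\quad\sum_em_ev_e^2=\sum_eJ_e^2/m_e=A(x)[\xi].
\]
The vector $v$ is the difference of a function $u$ on the vertices such that $u_{ij}-\xi_1i-\xi_2j$ is periodic. Let $U$ be equal to $u_{ij}$ on the square of the vertex $(i,j)$. We extend $U$ continuously, affinely on the edge squares and bilinearly on the face squares. Then $\nabla U$ is bounded, periodic and independent of $\eps$, and has mean $\xi/2$. It vanishes on the vertex squares. On the square of $e$, it is $v_e$ times the unit vector along $e$. Using $U$ in the definition of the effective tensor, together with (c), we get
\begin{equation}\label{upper}
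\sigma_\eps(x^\eps)[\xi/2]\le\tfrac1{16}A(x)[\xi]+o(1).
\end{equation}

Similarly, $J$ is the difference of a function $\psi$ on the faces, which is a periodic function plus a linear one. Let $\Psi$ be equal to $\psi_{ij}$ on the square of the face $(i,j)$. We extend $\Psi$ continuously, affinely on the edge squares and bilinearly on the vertex squares. The field $(\partial_2\Psi,-\partial_1\Psi)$ is bounded, periodic and divergence free, and has mean $\eta/8$. It vanishes on the face squares. On the square of $e$, it is $J_e$ times the unit vector along $e$. The resistivity of the vertex squares is $\eps/x_1$. So \eqref{dual} gives
\begin{equation}\label{lower}
\sigma_\eps(x^\eps)^{-1}[\eta/8]\le\tfrac1{16}A(x)^{-1}[\eta]+o(1).
\end{equation}
Both error terms are uniform for $|\xi|=1$. Thus \eqref{upper} and \eqref{lower} say that $\sigma_\eps(x^\eps)\le\frac14A(x)+o(1)$ and $\sigma_\eps(x^\eps)^{-1}\le4A(x)^{-1}+o(1)$. This proves the claim.

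The class $\cll^+$ is invariant under multiplication by positive constants and under the substitution $x\mapsto x^\eps$, because its generators are. The same is then true of $\overline{\cll^+}$. Since $A\notin\overline{\cll^+}$, the claim shows that $\sigma_\eps\notin\overline{\cll^+}$ for some $\eps$. By Theorem~\ref{Reit}, $\sigma_\eps$ is a limit of conductivity functions of composites of the materials in $\clg$ with polygonal phases. As $\overline{\cll^+}$ is closed, one of these functions lies outside it.
\end{proof}

\subsection*{Composites of isotropic phases}
We apply the proposition first to three isotropic materials.

\medskip
\textit{Proof of Theorem~\ref{Three}:} Take $\clg=\{x_1I,x_2I,x_3I\}$ and $Z_\eps=x_3I$ in Proposition~\ref{Realize}. We obtain a three-phase composite $\chi$ with polygonal phases such that $\sigma_\chi\notin\overline{\cll^+}$, and hence $\sigma_\chi\notin\overline{\cll_3}$. By the definition of pointwise convergence, this is the first assertion.

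For $n>3$, divide the third phase of $\chi$ in any way into $n-2$ phases. Suppose that the conductivity function of the new composite belongs to $\overline{\cll_n}$. Setting $x_3=\cdots=x_n$, we get $\sigma_\chi\in\overline{\cll_3}$, which is false. The case $n=2$ is Theorem~\ref{Milton}, and the case $n=1$ is trivial. \qed
\medskip

Although $\chi$ was found at high contrast, it can be told apart from all laminates near $x=(1,1,1)$.

\begin{Corollary}\label{Weak}
Let $\chi$ be the composite of Theorem~\ref{Three}.
\begin{enumerate}[\upshape(a)]
\item The set $F$ can be chosen inside any given non-empty open subset $O$ of $\R_+^3$, with $\delta$ depending on $O$.
\item There are $l\in\mathbb N$ and $\delta'>0$ such that, for every $\sigma\in\cll_3$, some Taylor coefficient of $\sigma_\chi-\sigma$ at $(1,1,1)$ of order at most $l$ has norm at least $\delta'$.
\end{enumerate}
\end{Corollary}

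\begin{proof}
For any three-phase composite, let $Y$ be multiplication by $\sum_a(x_a-1)\chi_a$ on $L^2(Q;\C^2)$. Let $\Gamma_0$ and $\Gamma_1$ be the orthogonal projections onto the constant fields and onto the gradients of periodic functions. The Euler equation of \eqref{cell} shows that the conductivity function is $I+\Gamma_0Y(I+\Gamma_1Y)^{-1}\Gamma_0$ on the polydisc $\{\max_a|x_a-1|<1\}$. So all conductivity functions are holomorphic there, with a common locally uniform bound. By Theorem~\ref{Reit} and Montel's theorem, the same holds for the members of $\cll_3$.

By homogeneity we may assume that $O$ lies in this polydisc. If (a) fails, there is a sequence in $\cll_3$ which converges to $\sigma_\chi$ on a dense subset of $O$. If (b) fails, there is a sequence whose Taylor coefficients all converge to those of $\sigma_\chi$. In either case, by Vitali's theorem, the sequence converges to $\sigma_\chi$ on the polydisc. By homogeneity it converges on all of $\R_+^3$. This contradicts Theorem~\ref{Three}.
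\end{proof}

\subsection*{Polycrystals with an isotropic phase}
A planar polycrystal is a composite of the materials $R\diag(x_2,x_3)R^T$, where $R$ is a rotation. By \cite{ClarkMil}, its conductivity function is a limit of those of hierarchical laminates of the same materials. We now add one isotropic material.

\begin{Theorem}\label{Poly}
There is a planar composite of $x_1I$, $\diag(x_2,x_3)$ and $\diag(x_3,x_2)$ whose conductivity function does not belong to the closure of
\[
\cll\big(\{x_1I\}\cup\{R\diag(x_2,x_3)R^T:R\in SO(2)\}\big).
\]
\end{Theorem}

\begin{proof}
The three materials satisfy conditions (a) and (b) of Proposition~\ref{Realize}. Let $Z_\eps$ be the laminate of $\diag(x_3,x_2)$ and $\diag(x_2,x_3)$ with normal $(1,0)$ and proportions $\sqrt\eps$, $1-\sqrt\eps$. The diagonal entries of $Z_\eps(x^\eps)$ are at most $\sqrt\eps\,x_3$ and $\sqrt\eps\,x_2+\eps x_3$. So (c) holds as well. The displayed class is contained in $\cll^+$, and the result follows from Proposition~\ref{Realize}.
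\end{proof}

\begin{Remark}
Our theorems compare a composite with a laminate at finitely many values of $x$ simultaneously. They do not decide whether, for one fixed real $x$ and fixed volume fractions, every planar effective tensor is a limit of those of laminates. We also do not know whether the composite in Theorem~\ref{Three} can be chosen so that $\sigma_\chi(x)$ is a scalar matrix for all $x$. The constants $\delta$, $\delta'$ and $l$ come from compactness arguments, and we have not estimated them.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{AglerM}
J. Agler and J. E. McCarthy, {\em Pick Interpolation and Hilbert Function Spaces}, American Mathematical Society, Providence, 2002.

\bibitem{Allaire}
G. Allaire, {\em Shape Optimization by the Homogenization Method}, Springer, New York, 2002.

\bibitem{Berg}
D. J. Bergman, {\em The dielectric constant of a composite material -- a problem in classical physics}, Phys. Rep. 43 (1978), 377--407.

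\bibitem{Bess}
M. F. Bessmertny\u{\i}, {\em On realizations of rational matrix functions of several complex variables}, Oper. Theory Adv. Appl. 134 (2002), 157--185.

\bibitem{BK}
K. Bickel and G. Knese, {\em Inner functions on the bidisk and associated Hilbert spaces}, J. Funct. Anal. 265 (2013), 2753--2790.

\bibitem{BP}
L. Borcea and G. C. Papanicolaou, {\em Network approximation for transport properties of high contrast materials}, SIAM J. Appl. Math. 58 (1998), 501--539.

\bibitem{ClarkMil}
K. E. Clark and G. W. Milton, {\em Modelling the effective conductivity function of an arbitrary two-dimensional polycrystal using sequential laminates}, Proc. Roy. Soc. Edinburgh Sect. A 124 (1994), 757--783.

\bibitem{GP}
K. Golden and G. Papanicolaou, {\em Bounds for effective parameters of multicomponent media by analytic continuation}, J. Statist. Phys. 40 (1985), 655--667.

\bibitem{Grab}
Y. Grabovsky, {\em From microstructure-independent formulas for composite materials to rank-one convex, non-quasiconvex functions}, Arch. Ration. Mech. Anal. 227 (2018), 607--636.

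\bibitem{KV}
D. S. Kalyuzhny\u{\i}-Verbovetzki\u{\i}, {\em On the Bessmertny\u{\i} class of homogeneous positive holomorphic functions of several variables}, Oper. Theory Adv. Appl. 149 (2004), 255--289.

\bibitem{Kirch}
B. Kirchheim, {\em Rigidity and Geometry of Microstructures}, Habilitation thesis, Universit\"at Leipzig, 2003.

\bibitem{Knese}
G. Knese, {\em Polynomials with no zeros on the bidisk}, Anal. PDE 3 (2010), 109--149.

\bibitem{Kum}
A. Kummert, {\em Synthesis of two-dimensional lossless $m$-ports with prescribed scattering matrix}, Circuits Systems Signal Process. 8 (1989), 97--119.

\bibitem{Mat}
J. Matou\v{s}ek, {\em On directional convexity}, Discrete Comput. Geom. 25 (2001), 389--403.

\bibitem{Mil86}
G. W. Milton, {\em A proof that laminates generate all possible effective conductivity functions of two-dimensional, two-phase media}, Advances in Multiphase Flow and Related Problems, SIAM, Philadelphia, 1986, 136--146.

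\bibitem{Mil87}
G. W. Milton, {\em Multicomponent composites, electrical networks and new types of continued fraction I}, Comm. Math. Phys. 111 (1987), 281--327.

\bibitem{MilBook}
G. W. Milton, {\em The Theory of Composites}, Cambridge University Press, Cambridge, 2002.

\bibitem{Mil21}
G. W. Milton, {\em Some open problems in the theory of composites}, Philos. Trans. Roy. Soc. A 379 (2021), 20200115.

\bibitem{MT}
F. Murat and L. Tartar, {\em $H$-convergence}, Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, Boston, 1997, 21--43.

\bibitem{Sverak}
V. \v{S}ver\'ak, {\em Rank-one convexity does not imply quasiconvexity}, Proc. Roy. Soc. Edinburgh Sect. A 120 (1992), 185--189.

\end{thebibliography}

\end{document}
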